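\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\vv}{\mathbf{v}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}
\numberwithin{equation}{section}
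\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{problem}{Mass Equidistribution Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{Mass Equidistribution for Archimedean Newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove arithmetic quantum unique ergodicity for cuspidal newforms on $\GL_n$, for every $n \geq 3$ and over every number field, as the archimedean parameters tend to infinity. The weights and spectral parameters may grow in any proportion, and neither a nondegeneracy condition nor the Ramanujan conjecture is assumed. When $n$ is odd or the field is totally complex, we prove the same for arbitrary unit vectors in place of newforms. In the remaining cases, arbitrary vectors equidistribute away from the directions that generalise holomorphic modular forms. The invariance property defining the archimedean newform allows us to treat these directions too.
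\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mass Equidistribution for $\GL_n$ Newforms}

The \emph{mass} of an $L^2$-normalised cusp form $\varphi$ on $\GL_n$ over a number field $F$ is the probability measure $\mu_{\varphi} \coloneqq |\varphi(g)|^2 \, dg$ on $[\GL_n] \coloneqq \PGL_n(F) \backslash \PGL_n(\A)$. The best understood integral against this measure is the Rankin--Selberg integral
\[\int_{[\GL_n]} |\varphi(g)|^2 E(g,s;\Phi) \, dg.\]
Humphries and Jo \cite{HJ} evaluate integrals of this kind for the \emph{global newform} $\varphi_{\pi}^{\circ}$ of a cuspidal automorphic representation $\pi$. Its local components are the newforms of Jacquet, Piatetski-Shapiro, and Shalika \cite{JPSS} at the finite places and those of Humphries \cite{Hum} at the infinite places.

The mirabolic Eisenstein series $E(g,s;\Phi)$ detect only a small part of the mass. For $n = 2$, the rest is governed by triple product $L$-functions. For $n \geq 3$, local trilinear forms are not unique, and no such formula is available. One still expects the mass to become uniform, in keeping with the conjecture of Rudnick and Sarnak \cite{RS}.

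Let $\lambda(\pi) = (\lambda_{\sigma})_{\sigma : F \to \CC}$ be the infinitesimal character of $\pi$ restricted to $\SL_n(F_{\infty})$, so that each $\lambda_{\sigma}$ is an $n$-tuple with sum zero. Before the mean is subtracted, an isobaric summand $D_{\kappa} \otimes \left|\det\right|^t$ at a real place contributes $t \pm \frac{\kappa - 1}{2}$. Thus the norm $|\lambda(\pi)|$ measures both weights and spectral parameters. We say that a sequence of probability measures on $[\GL_n]$ \emph{equidistributes} if each of its weak-$*$ limits is an $\SL_n(\A)$-invariant probability measure. For masses of representations without self-twists, this means convergence to $dg$; see Corollary \ref{cor:haar}.

\begin{problem}
Given cuspidal automorphic representations $\pi_i$ of $\GL_n(\A)$ with $|\lambda(\pi_i)| \to \infty$ and unit vectors $\varphi_i \in \pi_i$, determine whether $\mu_{\varphi_i}$ equidistributes.
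\end{problem}

The closest results in the literature are the following.
\begin{itemize}[leftmargin=*]
\item For Maass forms on $\GL_2$, the problem was solved over $\Q$ by Lindenstrauss \cite{Lin} and Soundararajan \cite{Sou}, and over number fields by Shem-Tov and Silberman \cite{SS} together with Zaman \cite{Zam}.
\item For holomorphic forms on $\GL_2$, it was solved over $\Q$ by Holowinsky and Soundararajan \cite{HS}. Marshall \cite{Mar} and Nelson \cite{Nel} extended their method, which uses the Ramanujan conjecture, to number fields.
\item In higher rank, Silberman and Venkatesh \cite{SV1,SV2} treated spherical forms with nondegenerate parameters on compact quotients attached to division algebras of prime degree. Shem-Tov \cite{She} showed that one Hecke prime suffices there.
\end{itemize}

We solve the problem for newforms whenever $n \geq 3$. Throughout, $S$ is a fixed finite set of places containing the archimedean ones, and $K^S \coloneqq \prod_{\pp \notin S} \GL_n(\OO_{\pp})$.

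\begin{theorem}
\label{thm:newforms}
Let $F$ be a number field and let $n \geq 3$. Let $\pi_i$ be unitary cuspidal automorphic representations of $\GL_n(\A)$, unramified outside $S$, with $|\lambda(\pi_i)| \to \infty$. Then the masses of the normalised global newforms $\varphi_{\pi_i}^{\circ}$ equidistribute. The same holds for any unit vectors $\varphi_i \in \pi_i$ that are fixed by $K^S$ and by $\SO(n - 1)$ at each real place.
\end{theorem}

This applies, for example, to cohomological representations of growing weight, and so gives an analogue of the theorem of Holowinsky and Soundararajan in every higher rank. The ramification at the finite places of $S$ may vary with $i$.

\subsection{Mass Equidistribution for Arbitrary Vectors}

Usually the choice of vector does not matter. We call $\lambda \neq 0$ of \emph{holomorphic type} if $n$ is even, $\lambda_{\sigma} = 0$ for every nonreal $\sigma$, and for every real $\sigma$, $\lambda_{\sigma}$ is a permutation of $c_{\sigma} (1,\ldots,1,-1,\ldots,-1)$ with $c_{\sigma} \geq 0$. The model is $D_{\kappa} \boxplus \cdots \boxplus D_{\kappa}$.

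\begin{theorem}
\label{thm:vectors}
Let $n \geq 2$, and let $\pi_i$ be unitary cuspidal automorphic representations of $\GL_n(\A)$, unramified outside $S$, with $|\lambda(\pi_i)| \to \infty$. Suppose that no limit point of $\lambda(\pi_i)/|\lambda(\pi_i)|$ is of holomorphic type; this is automatic if $n$ is odd or $F$ is totally complex. Then $\mu_{\varphi_i}$ equidistributes for every choice of $K^S$-fixed unit vectors $\varphi_i \in \pi_i$.
\end{theorem}

Our method gives no rate of convergence. It also leaves open the case of general vectors, such as those in the minimal $K$-type, in the directions of holomorphic type.

\subsection{Comparisons with Earlier Methods}

We follow the strategy of Lindenstrauss \cite{Lin}. A limit of masses is an average of measures $\mu_{\xi}$ indexed by microlocal directions $\xi \in \mathfrak{sl}_n(F_{\infty})$, and $\mu_{\xi}$ is invariant under the exponential of every polynomial in $\xi$. Nelson and Venkatesh \cite{NV} use invariance of this kind, together with Ratner's theorem, for vectors in a fixed representation. Since our $\xi$ can be very singular, we may have only a single flow at our disposal. We show that one unipotent flow, or one diagonal flow with two eigenvalues, forces $\mu_{\xi}$ to be uniform.

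Neither flow is available when $\xi$ is a multiple of a complex structure. This is why ergodic methods do not apply to holomorphic modular forms. However, a complex structure has invertible skew-symmetric part, whereas the $\SO(n - 1)$-invariance of the newform forces the skew-symmetric part of $\xi$ to have rank at most two. So for $n \geq 3$, newforms avoid these directions.

Three arithmetic inputs are needed.
\begin{itemize}[leftmargin=*]
\item In Section \ref{sec:cusps}, we show that no mass escapes. As in \cite{Sou}, we work at an extremal height. In place of multiplicativity of Fourier coefficients, we use a recurrence whose boundary terms at different primes are orthogonal. A Mackey decomposition replaces the Ramanujan conjecture.
\item In Section \ref{sec:subvarieties}, we show that proper subvarieties carry no mass. The induction on dimension and the use of split primes come from \cite{SS}. Parabolic and symplectic stabilisers are too large for a counting argument and are treated separately.
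\item In Section \ref{sec:diagonal}, we prove positivity of entropy by the method of \cite{BL,SV2}, adapted to large centralisers. We then apply the low entropy theorem of Einsiedler and Lindenstrauss \cite{EL1}.
\end{itemize}
Theorems \ref{thm:newforms} and \ref{thm:vectors} are proved in Section \ref{sec:newforms}, and Section \ref{sec:applications} contains two consequences.

\section{Preliminaries}

\subsection{Groups and Measures}

Let $n \geq 2$. We write $G \coloneqq \GL_n$, $G^S \coloneqq G(\A^S)$, $K_{\pp} \coloneqq G(\OO_{\pp})$, and $G_{\infty} \coloneqq \PGL_n(F_{\infty})$. We view $G_{\infty}$ as a real algebraic group, and $G_{\infty}^0$ is its identity component as a Lie group. We fix an open subgroup $K_S$ of $\prod_{\pp \in S} \PGL_n(\OO_{\pp})$, the product being over the finite places in $S$, and set
\[\widetilde{X} \coloneqq [\GL_n]/K_S, \qquad X \coloneqq \widetilde{X}/K^S.\]
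Then $X$ is a finite union of quotients $\Gamma \backslash G_{\infty}$ by irreducible lattices. We identify measures on $X$ with $K^S$-invariant measures on $\widetilde{X}$. Implied constants may depend on $n$, $F$, $S$, and $K_S$.

An \emph{eigenform} is a smooth $K^S$-fixed unit vector in a unitary cuspidal automorphic representation of $G(\A)$. We let $\MM$ be the set of probability measures on $X$ that are weak-$*$ limits of pushforwards of masses of eigenforms.

\subsection{Hecke Operators}

Let $\pp \notin S$ have norm $q$ and uniformiser $\varpi$, and give $K_{\pp}$ volume one. For $m \in \Z^n$, let $[m]$ be the characteristic function of $K_{\pp} \diag(\varpi^{m_1},\ldots,\varpi^{m_n}) K_{\pp}$. For $1 \leq j \leq n$, put
\[T_{\pp,j} \coloneqq q^{-\frac{j(n - j)}{2}} [\underbrace{1,\ldots,1}_{j},0,\ldots,0], \qquad \Theta_{\pp,j} \coloneqq q^{-\frac{j(n - 1)}{2}} [j,0,\ldots,0].\]
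On a spherical vector with Satake parameters $\alpha = (\alpha_1,\ldots,\alpha_n)$, $T_{\pp,j}$ acts by the elementary symmetric function $e_j(\alpha)$. We write $\theta_j(\alpha)$ for the eigenvalue of $\Theta_{\pp,j}$, and $\alpha_I \coloneqq \prod_{i \in I} \alpha_i$.

\begin{lemma}
\label{lem:amplifier}
If $|e_n(\alpha)| = 1$, then $\max_{1 \leq j \leq n} |\theta_j(\alpha)| \gg 1$. Moreover,
\begin{equation}
\label{eqn:square}
\Theta_{\pp,j} \Theta_{\pp,j}^{*} = \sum_{i = 0}^{j} O(q^{-i(n - 1)}) \, [i,0,\ldots,0,-i].
\end{equation}
\end{lemma}

\begin{proof}
By \cite[Chapters III and V]{Mac},
\[1 + (1 - q^{-1}) \sum_{j = 1}^{n} \theta_j(\alpha) x^j \equiv \prod_{i = 1}^{n} \frac{1 - q^{-1} \alpha_i x}{1 - \alpha_i x} \pmod{x^{n + 1}}.\]
Taking logarithms shows that if every $\theta_j(\alpha)$ is small, then so are the first $n$ power sums of $\alpha$, and hence so is $e_n(\alpha)$. For \eqref{eqn:square}, suppose that two lattices have a common sublattice with quotient $\OO_{\pp}/\pp^j$ in each. Their relative position is $(i,0,\ldots,0,-i)$ with $i \leq j$, and there are $O(q^{(j - i)(n - 1)})$ such sublattices.
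\end{proof}

\subsection{Hecke Measures}

We need a class of measures that contains $\MM$ and is closed under conditioning.

\begin{definition}
A \emph{Hecke system} consists of
\begin{itemize}[leftmargin=*]
\item a unitary representation $\rho$ of $G^S$, with a central character, on a separable Hilbert space $\HH$;
\item a projection-valued measure $\EE$ on $\widetilde{X}$ with $\rho(g) \EE(B) \rho(g)^{-1} = \EE(Bg^{-1})$;
\item a $K^S$-fixed unit vector $\vv$ that generates an irreducible generic representation of $G(F_{\pp})$ for each $\pp \notin S$.
\end{itemize}
The probability measure $\mu(B) \coloneqq \|\EE(B) \vv\|^2$ is called a \emph{Hecke measure}.
\end{definition}

\begin{lemma}
\label{lem:systems}
\leavevmode
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item Every element of $\MM$ is a Hecke measure.
\item Let $\mu$ be a Hecke measure and let $\Lambda$ be a Borel map from $\widetilde{X}$ to a standard Borel space. Suppose that for each $g \in G^S$, $\Lambda(xg) = \Lambda(x)$ outside an $\EE$-null set. Then almost every conditional measure of $\mu$ on the fibres of $\Lambda$ is a Hecke measure.
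\item Let $B \subset \widetilde{X}$ be $K^S$-invariant, let $f \coloneqq \EE(B)\vv$, and let $D$ be a double coset of $K^S$. Suppose that for each $x \in B$, at most $N$ cosets $tK^S \subset D \cup D^{-1}$ satisfy $xt \in B$. Then $|\langle \rho(1_D) f, f \rangle| \leq N \mu(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\mu_{\varphi_i} \to \mu$. Along a subsequence, $\langle f \rho(g) \varphi_i, f' \rho(g') \varphi_i \rangle$ converges for all $f,f' \in C_c(\widetilde{X})$ and $g,g' \in G^S/K^S$, where $\rho$ is right translation. The limits define a positive semidefinite form on $C_c(\widetilde{X}) \otimes \CC[G^S/K^S]$. Its Hausdorff completion $\HH$ carries $\rho$ and $\EE$, and we let $\vv$ be the limit of $f \otimes 1$ as $f$ increases to $1$. The matrix coefficient of $\vv$ at $\pp$ is the zonal spherical function of the limiting Satake parameters $\alpha$. By \cite{LRS}, $\bigl|\log_q |\alpha_i|\bigr| \leq \frac{1}{2} - \frac{1}{n^2 + 1}$, so the corresponding principal series is irreducible and hence generic.

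(ii) The projections $\EE(\Lambda^{-1}(\cdot))$ commute with $\rho$ and $\EE$, so $(\HH,\rho,\EE,\vv)$ decomposes as a direct integral over the target of $\Lambda$. Almost every component of $\vv$ is $K^S$-fixed and has the same Hecke eigenvalues as $\vv$.

(iii) We have $|\langle \rho(t) f, f \rangle| \leq \mu(B \cap Bt)^{1/2} \mu(B \cap Bt^{-1})^{1/2}$. Integrate over $t \in D$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Mass in the Cusps}
\label{sec:cusps}

\subsection{Heights}

For a subspace $W \subset F^n$ of dimension $k$, with Pl\"{u}cker vector $w$, and $x \in G(\A)$, put
\[d_W(x) \coloneqq -\log\left(\|x^{-1} w\| \left|\det x\right|^{k/n}\right),\]
where $\|\cdot\|$ is the standard ad\`{e}lic norm, formed with Euclidean norms at infinity. For $0 < k < n$, let $h_W \coloneqq d_W/(k(n - k))$, and let $\hgt \coloneqq \max_W h_W$. The sets $\{\hgt \leq t\} \subset [\GL_n]$ are compact by Mahler's criterion.

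\begin{lemma}
\label{lem:unique}
Let $c \coloneqq n^{-2}$ and $t > 0$. If $\hgt(x) < (1 + c)t$, then at most one subspace $W$ of each dimension satisfies $h_W(x) > (1 - c)t$.
\end{lemma}

\begin{proof}
We have $d_W + d_{W'} \leq d_{W \cap W'} + d_{W + W'}$; see \cite{Gra}. Two such subspaces of dimension $k$ would therefore give $m(1 - c) < (m - 1)(1 + c)$ with $m = k(n - k)$. This is false, as $2mc \leq 1/2$.
\end{proof}

Fix $k$, let $W \coloneqq F^k$, and let $P = MU$ be its stabiliser. Then $h \coloneqq h_W$ is a function on
\[Y \coloneqq P(F) \backslash \PGL_n(\A)/K_S.\]
A \emph{representation over $Y$} is a unitary representation $\HH$ of $G^S$ with a central character and an equivariant projection-valued measure on $Y$. An example is $L^2(P(F) \backslash G(\A),\omega)$ for a unitary central character $\omega$.

Since $Y$ maps equivariantly to $P(\A^S) \backslash G^S$, Mackey's imprimitivity theorem shows that $\HH$ is unitarily induced from a representation $\tau$ of $P(\A^S)$. Evaluation at the identity identifies $\HH^{K^S}$ with the space of vectors in $\tau$ fixed by $P(\A^S) \cap K^S$. The function $h$ acts on $\tau$ as a self-adjoint operator, and
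\begin{equation}
\label{eqn:shift}
h \tau(b) = \tau(b) (h - \eta(b)), \qquad \eta(b) \coloneqq \frac{\log\left|\det (b|_W)\right| - \frac{k}{n} \log\left|\det b\right|}{k(n - k)}.
\end{equation}
Let $R_{\pp} \coloneqq \tau(\diag(\varpi 1_k,1_{n - k}))$, and let $D_{\pp}$ be the projection onto the vectors fixed by $U(\OO_{\pp})$. The unitary operators $R_{\pp}$ commute, $R_{\pp}$ raises $h$ by $\frac{1}{n} \log q$, and $D_{\pp}$ commutes with $h$.

\begin{lemma}
\label{lem:recurrence}
Let $\vv \in \HH^{K^S}$ generate an irreducible generic representation $\pi_{\pp}$ of $G(F_{\pp})$ with Satake parameters $\alpha$. Put $N \coloneqq \binom{n}{k}$ and $1 - \sum_{j = 1}^{N} c_{\pp,j} x^j \coloneqq \prod_{|I| = k} (1 - \alpha_I^{-1} x)$. Then
\begin{equation}
\label{eqn:recurrence}
\vv = D_{\pp} \sum_{j = 1}^{N} c_{\pp,j} R_{\pp}^j \vv.
\end{equation}
The same identity holds pointwise for an eigenform, viewed as a function on $P(F) \backslash G(\A)$.
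\end{lemma}

\begin{proof}
Let $a \coloneqq \diag(\varpi 1_k,1_{n - k})$. The operator $\delta_P(a)^{-1/2} \int_{U(\OO_{\pp})} \pi_{\pp}(ua) \, du$ preserves the space of vectors fixed by the parahoric subgroup attached to $P$. This space projects isomorphically onto the $M(\OO_{\pp})$-invariants of the Jacquet module \cite{Cas}, where the operator has characteristic polynomial $\prod_{|I| = k} (x - \alpha_I)$. Now apply the Cayley--Hamilton theorem, noting that $(D_{\pp} R_{\pp})^j = D_{\pp} R_{\pp}^j$.
\end{proof}

\subsection{A Local Decomposition}

Call a unitary representation of a locally compact group \emph{tempered} if it is weakly contained in the regular representation. This property is preserved by restriction and induction. It can also be checked on a closed normal subgroup with abelian quotient.

In the next lemma, $V \coloneqq F_{\pp}^n$. For a proper subspace $W$, we write $P_W$ for its stabiliser, $U_W = \Hom(V/W,W)$ for the unipotent radical, and
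\[J_W \coloneqq \{g \in \GL(V) : (g - 1)V \subset W\} \cong \GL(W) \ltimes U_W.\]

\begin{lemma}
\label{lem:mackey}
Let $L$ be a closed subgroup with $J_W \subset L \subset P_W$. Every unitary representation $\tau$ of $L$ is a direct sum of boundedly many representations $\tau_0,\tau_1,\ldots$ such that $\tau_0$ is tempered on $J_W$, while for $\nu \geq 1$,
\[\tau_{\nu} = \Ind_{L'}^{L} \tau', \qquad J_{W'} \subset L' \subset L \cap P_{W'}, \qquad 0 \neq W' \subset W,\]
with $\tau'$ trivial on $U_{W'}$.
\end{lemma}

\begin{proof}
We induct on $\dim W$, the case $W = 0$ being trivial. Characters of $U_W$ are indexed by $\xi \in \Hom(W,V/W)$, and we decompose $\tau$ according to $\dim \ker \xi$. The part with $\xi = 0$ has the required form, with $W' = W$. By imprimitivity, each other part is induced from a representation $\sigma$ of the stabiliser $L_1$ of a subspace $W_1 \subsetneq W$, whose $U_W$-spectrum is carried by $\{\xi : \ker \xi = W_1\}$. We apply the induction hypothesis to $\sigma$ and $W_1$.

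It remains to show that $\Ind_{L_1}^{L} \sigma_0$ is tempered on $J_W$. As $L = J_W L_1$, it suffices that $\sigma_0$ be tempered on $J_W \cap L_1$. It is tempered on $J' \coloneqq J_{W_1} U_W$, because $J_{W_1}$ is normal in $J'$ with abelian quotient. The group $J'$ is normal in $J_W \cap L_1$, and the quotient $\GL(W/W_1)$ acts freely and properly on $\{\xi : \ker \xi = W_1\}$. Hence $\sigma_0|_{J_W \cap L_1}$ is induced from a representation of $J'$. That representation is weakly contained in $\sigma_0|_{J'}$, so is tempered.
\end{proof}

This construction uses only spectral measures of unipotent groups. Hence if $\chi$ is a unitary character that is trivial on unipotent elements, a unitary equivalence $\tau \to \tau \otimes \chi$ preserves each summand, and on $\tau_{\nu}$ it is induced by an equivalence $\tau' \to \tau' \otimes \chi$.

\begin{proposition}
\label{prop:dichotomy}
Let $\HH$ be a representation over $Y$ and let $\pp \notin S$. Then $\HH^{K^S}$ is an orthogonal sum of boundedly many subspaces $\HH_0,\HH_1,\ldots$, stable under the $T_{\pp,j}$ and the spectral projections of $h$, with the following properties.
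\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item On $\HH_0$, we have $\|T_{\pp,j}\| \leq 2^n$.
\item For $\nu \geq 1$, there is a unitary operator $Z$ on $\HH_{\nu}$ that commutes with the $T_{\pp,j}$ and shifts $h$ by a number $s$ with $|s| \asymp \log q$. For some $0 < r < n$, it satisfies
\[\prod_{|I| = r} (Z - z_I) = 0,\]
where symmetric polynomials in $z_1,\ldots,z_n$ are interpreted by setting $e_j(z) = T_{\pp,j}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:mackey} to the action of $L = P(F_{\pp})$ on $\tau$. Then apply it to $\tau_0$ with $V$ replaced by its dual. Both factors of $M(F_{\pp})$ act temperedly on the resulting summand, which defines $\HH_0$.

The cosets in the support of $T_{\pp,j}$ correspond to subspaces of $(\OO_{\pp}/\pp)^n$, so each $P(\OO_{\pp})$-orbit of cosets has a diagonal representative $m$. Thus $T_{\pp,j}$ is a sum, with positive coefficients independent of $\tau$, of the compressions of the $\tau(m)$ to the $P(\OO_{\pp})$-fixed vectors. On $\HH_0$, each compression has norm at most $\Xi_M(m)$, where $\Xi_M$ is Harish-Chandra's function. The resulting bound is the eigenvalue $e_j(1,\ldots,1)$ that we obtain when $\tau$ is the principal series of $M(F_{\pp})$ with trivial parameters. This proves (i).

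For a summand $\Ind_{L'}^{L} \tau'$ arising in the first step, let $z \in J_{W'}$ act by $\varpi$ on $W'$. It is central in $P_{W'}/U_{W'}$, so $\tau'(z)$ induces a unitary operator $Z$ commuting with $L$. By \eqref{eqn:shift}, $e^{ith}$ is an equivalence between $\tau$ and its twist by $e^{it\eta}$. The remark preceding the proposition shows that the summands are stable under $e^{ith}$ and that $Z$ shifts $h$ by $-\eta(z) = \frac{r}{nk} \log q$, where $r \coloneqq \dim W'$.

By induction in stages, the corresponding summand of $\HH$ is parabolically induced from the Levi quotient of $P_{W'}$. The operator $Z$ is the element of the spherical Hecke algebra of that quotient with Satake transform $z_1 \cdots z_r$, which gives the polynomial identity. The summands arising in the second step are treated dually.
\end{proof}

\subsection{Nonescape of Mass}

\begin{theorem}
\label{thm:tight}
There exists $\delta > 0$ such that every eigenform $\varphi$ satisfies
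\[\mu_{\varphi}\{\hgt \geq t\} \ll e^{-\delta(t - \sqrt{t})} \qquad \text{for all $t \geq 1$.}\]
\end{theorem}

\begin{proof}
We choose $\delta$ small in terms of $n$, and then $\varepsilon$ small in terms of $\delta$. Implied constants in exponents depend only on $n$.

Put $m(t) \coloneqq \mu_{\varphi}\{\hgt \geq t\}$ and $w(t) \coloneqq \delta(t - \sqrt{t})$. Cusp forms decay rapidly, so $m e^{w}$ is bounded on $[1,\infty)$, and we may assume that it is not identically zero. Choose $t$ at which it is at least half of its supremum. It suffices to bound $t$ independently of $\varphi$, so we suppose that $t \to \infty$ along a sequence of eigenforms. Rescale $\varphi$ so that $m(t) = 1$, and let $\beta \coloneqq w'(t) \in [\delta/2,\delta]$. The convexity of $w$ gives
\begin{equation}
\label{eqn:convex}
m(t + r) \leq 2 \exp\left(-\beta r - \frac{\delta r^2}{24 t^{3/2}}\right) \qquad \text{for $|r| \leq t/2$.}
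\end{equation}
With $b \coloneqq 4/\delta$, we have $m(t + b) \leq 1/2$. So for some $k$, the set where $t \leq \hgt < t + b$ and $\hgt$ is attained in dimension $k$ has mass $\gg 1$. We use this $k$ to define $Y$.

Let $f \in L^2(P(F) \backslash G(\A),\omega_{\pi})$ be the restriction of $\varphi$ to the set where $h > (1 - c)t$ and $\hgt < (1 + c)t$. This subset of $Y$ injects into $\widetilde{X}$ by Lemma \ref{lem:unique}. Put $Q \coloneqq e^{\varepsilon t}$ and $f_I \coloneqq 1_I(h - t) f$. By \eqref{eqn:convex},
\begin{equation}
\label{eqn:profile}
\|f_{[0,b]}\| \gg 1, \qquad \|f_{[r,\infty)}\| = \begin{dcases*}
O(e^{-\beta r/2}) & if $|r| \ll \log Q$, \\
o(e^{-\beta r/2}) & if $|r| \asymp \log Q$.
\end{dcases*}
\end{equation}
By the prime ideal theorem and the pigeonhole principle, there are a number $\ell$ and a set $\PP$ of at least $Q^{1/3}$ primes outside $S$ with $Q \leq q \leq 2Q$ and $|\log q - \ell| \leq Q^{-1/2}$.

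For $\pp \in \PP$, the Hecke eigenvalue equations and \eqref{eqn:recurrence} hold for $\varphi$. They involve operators of norm $Q^{O(1)}$ that change $h$ and $\hgt$ by $O(\log Q)$. In the range $|h - t| \ll \log Q$, they therefore hold for $f$ up to an error coming from the region $\hgt \geq (1 + c/2)t$. By \eqref{eqn:convex}, this error has norm at most $Q^{O(1)} e^{-c\delta t/8}$. We choose $\varepsilon$ so that this remains $o(1)$ after multiplication by any of the factors $Q^{O(1)}$ below, and call such errors negligible.

\emph{Step 1: the Satake parameters at $\pp \in \PP$ are $O(Q^{O(\delta)})$.} Write $f = \sum_{\nu} f^{\nu}$ as in Proposition \ref{prop:dichotomy}. For $\nu \geq 1$, put $\sum_i b_i x^i \coloneqq \prod_{|I| = r} (x - \alpha_I)$. By part (ii) of that proposition, $\sum_i b_i Z^i$ is a combination of the operators $T_{\pp,j} - e_j(\alpha)$, with coefficients that are fixed polynomials in $Z$, the $T_{\pp,j}$, and $\alpha$. So $\sum_i b_i Z^i f^{\nu}$ is negligible in the range $|h - t| \ll \log Q$.

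Choose $i_0$ to maximise $|b_i| e^{\beta is/2}$. As the polynomial is monic, $|b_{i_0}| \geq Q^{-O(1)}$. Restricting to $h - t \in [0,b] + i_0 s$ and using \eqref{eqn:profile}, we get
\[\|f^{\nu}_{[0,b]}\| \leq \sum_{i \neq i_0} e^{\beta (i_0 - i)s/2} \|f_{[0,b] + (i_0 - i)s}\| + o(1) = o(1).\]
Hence $\|f^0_{[0,b]}\| \gg 1$. Part (i) of the proposition now gives
\[|e_j(\alpha)| \ll \|f_{[-O(\log Q),\infty)}\| + o(1) \ll Q^{O(\delta)}.\]
Since $|e_n(\alpha)| = 1$, it follows that $c_{\pp,j} \ll Q^{O(\delta)}$ as well.

\emph{Step 2: averaging the recurrence.} Let $\psi$ be a $1$-Lipschitz function with $1_{[0,b]} \leq \psi \leq 1_{[-1,b + 1]}$. Put
\[\psi_i \coloneqq e^{\beta i\ell/(2n)} \psi(h - t - i\ell/n), \qquad u_i \coloneqq \psi_i f, \qquad g_{\pp} \coloneqq \sum_{j = 1}^{N} c_{\pp,j} R_{\pp}^j f.\]
By \eqref{eqn:profile}, $\|u_0\| \gg 1$, while $\|u_i\| = o(1)$ for $0 < |i| \leq N$. For $0 \leq i \leq N$, \eqref{eqn:recurrence} gives
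\[u_i = \psi_i g_{\pp} - (1 - D_{\pp}) \psi_i g_{\pp}\]
up to a negligible error. The vector $(1 - D_{\pp}) \psi_i g_{\pp}$ has norm $O(Q^{O(\delta)})$. It is killed by $D_{\pp}$ and fixed by $D_{\pp'}$ for every $\pp' \neq \pp$. These vectors are therefore mutually orthogonal, and their average over $\PP$ has norm $O(Q^{O(\delta) - 1/6})$. By \eqref{eqn:shift}, we also have
\[\psi_i R_{\pp}^j f = e^{\beta j\ell/(2n)} R_{\pp}^j u_{i - j} + O(Q^{O(\delta) - 1/2}).\]
If $\delta$ is small enough, averaging over $\PP$ yields
\begin{equation}
\label{eqn:normal}
\sum_{j = 0}^{N} A_j u_{i - j} = o(1), \qquad A_0 \coloneqq -1, \quad A_j \coloneqq \frac{e^{\beta j\ell/(2n)}}{|\PP|} \sum_{\pp \in \PP} c_{\pp,j} R_{\pp}^j.
\end{equation}

The $A_j$ are commuting normal operators. Partition their joint spectrum according to which $|A_i|$ is largest, and let $\Pi_0,\ldots,\Pi_N$ be the spectral projections. On the range of $\Pi_i$, the operators $A_i^{-1}$ and $A_i^{-1} A_j$ are contractions. So the $i$-th identity in \eqref{eqn:normal} gives
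\[\|\Pi_i u_0\| \leq \sum_{j \neq i} \|u_{i - j}\| + o(1) = o(1).\]
Summing over $i$ contradicts $\|u_0\| \gg 1$.
\end{proof}

\section{Mass on Subvarieties}
\label{sec:subvarieties}

For $\VV \subset G_{\infty}$, let $[\VV]$ denote the image of $\VV \times \PGL_n(\A_{\mathrm{fin}})$ in $\widetilde{X}$. This set is $G^S$-invariant. We use three known results.
\begin{enumerate}[leftmargin=*,label=\textup{(\Alph*)}]
\item An irreducible Lie subalgebra of $\mathfrak{gl}_n(\CC)$ containing the scalars and a matrix of rank one is $\mathfrak{gl}_n$ or $\mathfrak{gsp}_n$ \cite{GQS}.
\item A generic irreducible representation of $\GL_n(F_{\pp})$ has no nonzero $\Sp_n(F_{\pp})$-invariant functional \cite{HR}.
\item Let $n \geq 4$, and let $\tau$ be a unitary representation of $\Sp_n(F_{\pp})$ without nonzero invariant vectors. For a spherical unit vector $w$, we have
\[\langle \tau(\diag(\varpi^i,1,\ldots,1,\varpi^{-i})) w, w \rangle \ll_i q^{-i}.\]
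This is the bound of Oh \cite[Theorem 1.1]{Oh} for the system of long roots.
\end{enumerate}

\begin{theorem}
\label{thm:subvarieties}
If $\mu$ is a Hecke measure and $\VV$ is a proper real algebraic subvariety of $G_{\infty}$, then $\mu([\VV]) = 0$.
\end{theorem}

\begin{proof}
Otherwise, choose an irreducible counterexample $\VV$ of least dimension, and let $\Delta$ be its stabiliser in $\PGL_n(F)$ under left translation. For $\gamma \notin \Delta$, the set $[\VV \cap \gamma \VV]$ is null. We remove these sets from $[\VV]$ and restrict the Hecke system to what remains. Then $\EE$ lifts to an equivariant projection-valued measure on $\Delta \backslash \PGL_n(\A)/K_S$. The Zariski closure $\mathbf{H}$ of $\Delta$ in $\Res_{F/\Q} \PGL_n$ preserves $\VV$, so it is a proper subgroup.

\emph{Case 1: $\Delta$ preserves a proper nonzero subspace of $F^n$.} After translating $\VV$, we may regard $\HH$ as a representation over $Y$. In Proposition \ref{prop:dichotomy}, the component of $\vv$ in $\HH_{\nu}$ with $\nu \geq 1$ is killed by $\prod_I (Z - \alpha_I)$. Since $Z$ shifts $h$, it has no eigenvectors, so this component vanishes. Thus $|e_j(\alpha)| \leq 2^n$ at every $\pp \notin S$, and so $c_{\pp,j} \ll 1$. By \eqref{eqn:recurrence},
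\[1 = \sum_{j = 1}^{N} c_{\pp,j} \langle R_{\pp}^j \vv, \vv \rangle.\]
The right-hand side tends to zero as $q \to \infty$, because $R_{\pp}^j$ shifts $h$ by $\frac{j}{n} \log q$. This is a contradiction.

\emph{Case 2: $\Delta$ acts irreducibly on $F^n$.} Over $F$, the group $\Res_{F/\Q} \PGL_n$ has a canonical direct factor $\PGL_n$. The group $\mathbf{H}$ does not contain this factor, since it would then contain all of its Galois conjugates. Let $H \subsetneq \GL_n$ be the identity component of the preimage of their intersection. As $\Delta$ normalises $H$, Clifford theory shows that $H$ is reductive and that its absolutely irreducible constituents on $\overline{F}^n$ have a common dimension $d$, which divides $n$.

Let $p$ tend to infinity through rational primes that split completely in a finite extension of $F$ splitting $H$, and choose $\pp \mid p$. Let $K_p \coloneqq \prod_{\pp' \mid p} K_{\pp'}$, and let $H_p \subset G(F \otimes \Q_p)$ be the preimage of $\mathbf{H}(\Q_p)$. For large $p$,
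\begin{equation}
\label{eqn:returns}
H_p K_p \cap G(F_{\pp}) = H(F_{\pp}) K_{\pp}.
\end{equation}
Indeed, the quotient of $\mathbf{H}_F$ by the image of $H$ is finite over the complementary factor. So an element of $\mathbf{H}(\Q_p)$ that is integral at each $\pp' \neq \pp$ has integral image in this quotient. By Lang's theorem and Hensel's lemma, that image lifts to $\mathbf{H}(\Z_p)$.

Let $B_p$ be the set of points whose component at $p$ lies in $H_p K_p$, and let $f \coloneqq \EE(B_p) \vv$. Each point lies in $B_p$ for all large $p$, so $\|\vv - f\| \to 0$. By imprimitivity, $\HH$ is induced from a representation $\tau$ of $H_p$. Then $f$ corresponds to a vector $w \in \tau$ of the same norm, fixed by $H_p \cap K_p$. By \eqref{eqn:returns} and the Cartan decomposition of $H(F_{\pp})$,
\begin{equation}
\label{eqn:cartan}
|\langle [m] f, f \rangle| \ll \sum_{\chi} p^{\langle 2\rho_H,\chi \rangle} |\langle \tau(\chi(p)) w, w \rangle|.
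\end{equation}
Here $\chi$ runs over the dominant cocharacters of $H$ with weights $m$ on $F_{\pp}^n$, and $\langle 2\rho_H,\chi \rangle$ is the sum of the positive weights of $\chi$ on $\mathfrak{h} \coloneqq \operatorname{Lie} H$. We claim that for $1 \leq i \leq n$,
\begin{equation}
\label{eqn:claim}
\langle [i,0,\ldots,0] f, f \rangle \ll p^{i(n - 2)/2}, \qquad \langle [i,0,\ldots,0,-i] f, f \rangle \ll p^{i(n - 1)}.
\end{equation}
There are three possibilities.
\begin{itemize}[leftmargin=*]
\item Suppose that $d \leq n/2$. Then $H$ lies in a conjugate of $\GL_d \times \cdots \times \GL_d$. The exponents in \eqref{eqn:cartan} are at most $i(d - 1)$ and $2i(d - 1)$ respectively.
\item Suppose that $d = n$ and that $\mathfrak{h}$ contains no matrix of rank one over $\overline{F}$. There are no cocharacters of the first kind. For one of the second kind, with weight spaces $V_i,V_0,V_{-i}$, the algebra $\mathfrak{h}$ meets $\Hom(V_{-i},V_i)$ and $\Hom(V_0,V_i)$ trivially. So its only positive weight is $i$, with multiplicity at most $\dim \Hom(V_{-i},V_0) = n - 2$.
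\item Otherwise, $H$ is a symplectic similitude group with $n \geq 4$, by (A). Again there are no cocharacters of the first kind. The one of the second kind has exponent $in$. The subgroup $\Sp_n(F_{\pp})$ is normal in $H_p$, and by (B), $\vv$ has no component in the representation induced from its invariants in $\tau$. So $w$ is orthogonal to these invariants, and (C) saves a factor $p^i$.
\end{itemize}
This proves \eqref{eqn:claim}. By \eqref{eqn:square}, we get $\langle \Theta_{\pp,j} f, f \rangle \to 0$ and $\|\Theta_{\pp,j}^{*} f\| \ll 1$. Hence for each $j \leq n$,
\[\theta_j(\alpha) \|f\|^2 = \langle \Theta_{\pp,j} f, f \rangle + \langle \vv - f, \Theta_{\pp,j}^{*} f \rangle \to 0.\]
This contradicts Lemma \ref{lem:amplifier}.
\end{proof}

\begin{corollary}
\label{cor:unipotent}
A Hecke measure that is invariant under a nontrivial one-parameter unipotent subgroup of $G_{\infty}$ is $G_{\infty}^0$-invariant.
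\end{corollary}

\begin{proof}
Let $y$ generate the subgroup. By Ratner's theorem \cite{Rat}, each ergodic component is the homogeneous measure on a closed orbit $\Gamma L g$ with $gyg^{-1} \in \operatorname{Lie} L$, where $L$ belongs to a countable collection of closed connected subgroups; see also \cite[\S 2]{DM}. If $L \neq G_{\infty}^0$, then $L$ contains no simple factor of $G_{\infty}^0$, because $\Gamma$ is irreducible. So $\{g : gyg^{-1} \in \operatorname{Lie} L\}$ is a proper subvariety. By Theorem \ref{thm:subvarieties}, these components have total mass zero.
\end{proof}

\section{Diagonal Flows}
\label{sec:diagonal}

Fix an archimedean place $v$ and an idempotent $\iota \in \Mat_{n \times n}(F_v)$ of rank $r$, with $0 < r < n$. Let $a_t \coloneqq \exp(t\iota) \in G_{\infty}$. For a fixed compact neighbourhood $B_0$ of the identity in $G_{\infty}$, put $B_T \coloneqq \bigcap_{|t| \leq T} a_t B_0 a_{-t}$.

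\subsection{Entropy}

\begin{lemma}
\label{lem:tubes}
There exist $\delta,\kappa > 0$, depending only on $n$ and $F$, with the following property. Let $\mu$ be a Hecke measure and let $\Omega \subset X$ be compact. If $x$, $xa_{\kappa T}$, and $xa_{-\kappa T}$ lie in $\Omega$, then $\mu(xB_T) \ll_{\Omega,\iota,B_0} e^{-\delta T}$.
\end{lemma}

\begin{proof}
We choose $\kappa$ small, then $\delta$ small in terms of $\kappa$, and may assume that $T$ is large. Put $Q \coloneqq e^{2\delta T}$. Call a vector over $F$ \emph{small} if its coordinates are algebraic integers whose conjugates are all at most $Q^{O(1)}$ in absolute value. A nonzero small number has absolute value at least $Q^{-O(1)}$ at $v$, and is divisible by $O(1)$ primes of norm in $[Q,2Q]$.

Represent $x$ by an element $g$ of a fixed compact subset of $G(\A)$ that is trivial at all large primes. Let $t$ lie in the support of $\Theta_{\pp,j} \Theta_{\pp',j}^{*}$, where $j \leq n$ and $\pp,\pp'$ have norms in $[Q,2Q]$. If $xB_T t$ meets $xB_T$, then there exists $\gamma \in \PGL_n(F)$ with $\gamma g b' \in gbt K_S K^S$ for some $b,b' \in B_T$. We call $\gamma$ a \emph{return}. It has height $Q^{O(1)}$, so is represented by a small matrix. This matrix commutes with $g_v \iota g_v^{-1}$ up to an error $Q^{O(1)} e^{-T}$.

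Let $\mathcal{C} \subset \Mat_{n \times n}(F)$ be the commutant of the set of all returns. By Cramer's rule, $\mathcal{C}$ has a small basis, and some $\iota' \in \mathcal{C} \otimes_F F_v$ lies within $Q^{O(1)} e^{-T}$ of $g_v \iota g_v^{-1}$.

\emph{The $\mathcal{C}$-module $F^n$ has no one-dimensional subquotient.} Suppose that it has one, with character $\chi$. The radical $\mathcal{J}$ of $\mathcal{C}$ is the kernel of the trace form, so the subspaces $\mathcal{J}^i F^n$ have small bases. The values of $\chi$ on the small basis of $\mathcal{C}$ are eigenvalues, so are small. Solving for a $\chi$-eigenvector in a semisimple layer $\mathcal{J}^i F^n/\mathcal{J}^{i + 1} F^n$, we obtain submodules $W_1 \subset W_2$ with small bases and $\dim W_2/W_1 = 1$. Put
\[s_i \coloneqq \Tr(\iota'|_{W_i}) - \frac{r}{n} \dim W_i.\]
Then $s_2 - s_1 = \chi(\iota') - r/n$, and $\chi(\iota')$ is within $o(1)$ of $0$ or $1$. So $|\Re(s_i)| \geq 1/(3n)$ for some $i$, and this $W_i$ is neither $0$ nor $F^n$. For $|t| \leq \kappa T$, we may replace $g_v \iota g_v^{-1}$ by $\iota'$ when computing $d_{W_i}(ga_t)$, at the cost of an error $O(1)$. This gives
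\[d_{W_i}(ga_t) \geq [F_v : \R] \, t \, \Re(s_i) - O(\log Q).\]
For one of $t = \pm \kappa T$, this tends to infinity with $T$, contradicting $xa_{\pm \kappa T} \in \Omega$.

\emph{Counting returns.} A simple constituent of $\overline{F}^n$ with multiplicity greater than $n/2$ would be one-dimensional and defined over $F$. So a generic element of $\mathcal{C}$ has no eigenvalue of algebraic multiplicity greater than $n/2$. The failure of this condition is defined by fixed polynomials over $\Z$. Hence some small $y \in \mathcal{C}$ satisfies it modulo all but $O(1)$ primes of norm in $[Q,2Q]$. We discard the exceptional primes.

For a return, the lattice $t_{\pp} \OO_{\pp}^n$ is homothetic to $\gamma \OO_{\pp}^n$, so it is stable under $y$. Stable lattices split along the decomposition of $\OO_{\pp}^n$ given by the distinct irreducible factors of the characteristic polynomial of $y$ modulo $\pp$. A stable lattice in relative position $(\pm j,0,\ldots,0)$ or $(i,0,\ldots,0,-i)$ differs from $\OO_{\pp}^n$ only in summands belonging to linear factors, and these have rank at most $n/2$. The numbers of such lattices are therefore $O(q^{j(n - 2)/2})$ and $O(q^{i(n - 2)})$ respectively.

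\emph{Amplification.} By Lemma \ref{lem:amplifier}, there exist $j \leq n$ and a set $\PP$ of $\gg Q/\log Q$ of the remaining primes at which $|\theta_j(\alpha)| \gg 1$. Choose $x_{\pp}$ of modulus one so that $A \coloneqq \sum_{\pp \in \PP} x_{\pp} \Theta_{\pp,j}$ has eigenvalue $\gg |\PP|$ on $\vv$. Let $f \coloneqq \EE(xB_T) \vv$. By \eqref{eqn:square} and Lemma \ref{lem:systems} (iii),
\[|\PP|^2 \mu(xB_T)^2 \ll |\langle \vv, A^{*} f \rangle|^2 \leq \langle AA^{*} f, f \rangle \ll \left(|\PP| + \frac{|\PP|^2}{Q}\right) \mu(xB_T).\]
Thus $\mu(xB_T) \ll Q^{-1} \log Q$.
\end{proof}

\begin{proposition}
\label{prop:entropy}
Every $a_t$-invariant Hecke measure $\mu$ has positive entropy.
\end{proposition}

\begin{proof}
Suppose not. Let $\varepsilon > 0$ be small, and choose a compact set $\Omega$ with $\mu(\Omega) > 1 - \varepsilon$. Partition $X$ into $X \setminus \Omega$ and finitely many sets of diameter less than $r_0$, where $r_0$ is small compared with $B_0$ and with the injectivity radius on $\Omega$. Refine this partition by $a_i$ for integers $|i| \leq T$. As the entropy is zero, for large $T$ some $e^{\varepsilon T}$ atoms cover a set of measure $9/10$. By Markov's inequality, this set has a subset $X_T$ of measure at least $1/2$ whose points $x$ satisfy $x, xa_{\pm \kappa T} \in \Omega$ and have $xa_i \notin \Omega$ for only $O(\varepsilon T)$ of these $i$.

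Follow an atom meeting $X_T$ forwards and backwards in time, subdividing it so that the lifts of its pieces to $G_{\infty}$ keep diameter less than $r_0$. No subdivision is needed at a time when the atom lies in $\Omega$. At any other time, each piece is cut into a number of parts bounded independently of $\Omega$ and $r_0$. So $X_T$ is covered by $e^{O(\varepsilon T)}$ sets $xB_T$ with $x \in X_T$, where the implied constant is independent of $\Omega$. For small $\varepsilon$, this contradicts Lemma \ref{lem:tubes}.
\end{proof}

\subsection{Measure Rigidity}

Now let $U$ be the horospherical subgroup contracted by $a_1$. It is a real vector space on which $a_t$ acts by dilations. For an $a_t$-invariant probability measure $\mu$, let $\mu_x^U$ denote its leafwise measures, which are Radon measures on $U$ defined up to scalars. We use the following standard properties \cite[\S\S 6--7]{EL2}.
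\begin{itemize}[leftmargin=*]
\item On a conull set, $\mu_{xu}^U$ is the translate of $\mu_x^U$ by $u$, and $\mu_{xa_t}^U$ is its dilate.
\item An $a_t$-invariant function is constant along $U$-orbits on a conull set. So leafwise measures are unchanged by multiplying $\mu$ by an invariant density or by conditioning on an invariant map.
\item Almost every $\mu_x^U$ is either a point mass or infinite. If it is almost always a point mass, the entropy is zero.
\item If almost every $\mu_x^U$ is invariant under a fixed subspace of $U$, then so is $\mu$.
\end{itemize}
We also need the following consequence of the low entropy theorem.

\begin{theorem}[{Einsiedler--Lindenstrauss \cite[Theorem 1.4]{EL1}; see also \cite[\S 6]{EL3}}]
\label{thm:EL}
Let $\mu$ be an $a_t$-invariant probability measure on $\Gamma \backslash G_{\infty}$, and let $U' \subset U$ be a nonzero subspace. Suppose that almost every $\mu_x^{U'}$ is infinite and has support spanning $U'$. Then at least one of the following holds.
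\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item Every conull set contains two distinct points of one $U$-orbit with the same leafwise measure $\mu_x^{U'}$.
\item There exist a compact set of positive measure and $r_0 > 0$ such that any two of its points within distance $r_0$ having the same leafwise measure $\mu_x^{U'}$ lie on one orbit of the centraliser of $U'$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:diagonal}
Every $a_t$-invariant Hecke measure $\mu$ is $G_{\infty}^0$-invariant.
\end{theorem}

\begin{proof}
We may assume that $\vv$ generates $\HH$ under $\rho$ and $\EE$. Then $\EE$ has the same null sets as a convex combination $\overline{\mu}$, with positive coefficients, of the countably many $G^S$-translates of $\mu$. Each translate of $\overline{\mu}$ is $a_t$-invariant and equivalent to $\overline{\mu}$. So $\Lambda(x) \coloneqq \overline{\mu}_x^U$ is $G^S$-invariant in the sense of Lemma \ref{lem:systems} (ii), and it equals $\mu_x^U$ for $\mu$-almost every $x$. Applying Proposition \ref{prop:entropy} after conditioning, we see that $\Lambda(x)$ is almost never a point mass.

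Let $U(x) \neq 0$ be the span of the support of $\Lambda(x)$. Let $I(x)$ be the closed group of translations that multiply $\Lambda(x)$ by a scalar. Along the flow, the distance from $0$ to the nonidentity components of $I(x)$ varies exponentially. By Poincar\'{e} recurrence, $I(x)$ is almost always a subspace. The logarithm of the scalar is a linear form on $I(x)$, and it vanishes for the same reason. The map $x \mapsto (U(x),I(x))$ is invariant under $a_t$ and $G^S$. Conditioning on it, we may assume that $U(x) = U'$ and $I(x) = I$ are constant. Then $\mu_x^{U'} = \mu_x^U$.

If $I \neq 0$, then $\mu$ is $I$-invariant and Corollary \ref{cor:unipotent} applies. Suppose that $I = 0$. Then alternative (i) of Theorem \ref{thm:EL} fails, so (ii) holds. It follows that with positive probability, a conditional measure of $\mu$ on a fibre of $\Lambda$ gives positive mass to a single orbit of the centraliser of $U'$. These conditional measures are Hecke measures by Lemma \ref{lem:systems} (ii), and a coset of this centraliser is a proper subvariety. This contradicts Theorem \ref{thm:subvarieties}.
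\end{proof}

\section{Archimedean Newforms}
\label{sec:newforms}

\subsection{Microlocal Limits}

Identify $\mathfrak{g} \coloneqq \mathfrak{sl}_n(F_{\infty})$ with its dual via $\Tr_{F_{\infty}/\R} \Tr(xy)$, and let $\Sigma \subset \mathfrak{g}$ be a unit sphere. Left-invariant vector fields identify the cosphere bundle of $X$ with $X \times \Sigma$. For a homogeneous invariant polynomial $\beta$ on $\mathfrak{g}_{\CC}$, let $z_{\beta}$ be the corresponding element of the centre of the enveloping algebra under the Harish-Chandra isomorphism. It has principal symbol $\beta(i\xi)$ and acts on $\pi$ by $\beta(\lambda(\pi))$.

Locally on $X$, an eigenform is a function on $\SL_n(F_{\infty})$ with values in $L^2(K_S)$, and scalar pseudodifferential operators act on such functions. Let $\varphi_i$ be eigenforms whose parameters $\lambda_i$ satisfy $|\lambda_i| \to \infty$. We pass to a subsequence along which $\lambda_i/|\lambda_i|$ has a limit $\lambda_{\infty}$.

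\begin{proposition}
\label{prop:microlocal}
Along a subsequence, there is a probability measure $\nu$ on $X \times \Sigma$ such that
\begin{equation}
\label{eqn:defect}
\langle A \varphi_i, \varphi_i \rangle \to \int_{X \times \Sigma} a \, d\nu
\end{equation}
for every compactly supported classical pseudodifferential operator $A$ of order zero with principal symbol $a$. For almost every $\xi \in \Sigma$, the conditional measure $\mu_{\xi}$ on $X$ belongs to $\MM$ and is invariant under $\exp(F_v[\xi_v])$ for each archimedean place $v$.
\end{proposition}

\begin{proof}
Choose $\beta$ of positive degree with $\beta(\lambda_{\infty}) \neq 0$. If $A$ is smoothing and compactly supported, then $A\varphi_i = \beta(\lambda_i)^{-1} A z_{\beta} \varphi_i \to 0$ in $L^2$. By approximation, the same holds when $A$ has negative order. G\aa{}rding's inequality then yields a microlocal defect measure $\nu$ satisfying \eqref{eqn:defect}, as in \cite{Ger}. It has total mass one by Theorem \ref{thm:tight}.

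For any $\beta$, the operator $z_{\beta}$ and its adjoint act on $\varphi_i$ by conjugate scalars, so $\langle [z_{\beta},A] \varphi_i, \varphi_i \rangle = 0$. Taking $A$ of order $1 - \deg \beta$ shows that $\nu$ is annihilated by the Hamiltonian vector field of $\beta$. As $\beta$ is invariant, this field fixes $\xi$ and differentiates along $X$ in the direction $\nabla \beta(\xi)$. The real and imaginary parts of these gradients span the trace zero part of $\bigoplus_v F_v[\xi_v]$. This proves the invariance.

Finally, let $b \in C^{\infty}(\Sigma)$. Choose a left-invariant pseudodifferential operator $B$ of order zero with principal symbol $b$, given by right convolution with a compactly supported distribution on $\SL_n(F_{\infty})$. Then $B\varphi_i$ is a multiple of an eigenform. By \eqref{eqn:defect}, $|B\varphi_i|^2 \, dg$ tends to $\int |b(\xi)|^2 \mu_{\xi} \, d\overline{\nu}(\xi)$, where $\overline{\nu}$ is the marginal of $\nu$ on $\Sigma$. If this limit is nonzero, its normalisation lies in $\MM$ by Theorem \ref{thm:tight}. By differentiation of measures, almost every $\mu_{\xi}$ is a limit of such normalisations, so it too lies in $\MM$.
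\end{proof}

We note a consequence of \eqref{eqn:defect}. Suppose that $D_i \varphi_i = 0$, where the $D_i$ are left-invariant differential operators of order at most $d$ converging to $D$. Composing with operators of order $-d$, we see that the symbol of $D$ of order $d$ vanishes on the support of $\nu$.

\subsection{Elliptic Directions}

Call $\xi \in \Sigma$ \emph{elliptic} if $F_v[\xi_v]$ is a field for every archimedean $v$. Since $\xi_v$ has trace zero, this means that $\xi_v = 0$ at each complex place, while at each real place either $\xi_v = 0$ or $\xi_v^2$ is a negative scalar.

\begin{lemma}
\label{lem:newform}
Suppose that $n \geq 3$ and that each $\varphi_i$ is fixed by $\SO(n - 1)$ at every real place. Then no point $(x,\xi)$ in the support of $\nu$ has $\xi$ elliptic.
\end{lemma}

\begin{proof}
At a real place $v$, each $y \in \mathfrak{so}(n - 1)$ annihilates $\varphi_i$, so $\Tr(\xi_v y) = 0$. The upper left $(n - 1) \times (n - 1)$ block of $\xi_v$ is therefore symmetric, and $\xi_v - {}^{t}\xi_v$ has rank at most $2$. If $\xi$ were elliptic, we would have $\xi_v^2 = -c$ with $c > 0$ at some real place. For every nonzero $w \in \R^n$, we would then get
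\[\langle (\xi_v - {}^{t}\xi_v) w, \xi_v w \rangle = \|\xi_v w\|^2 + c \|w\|^2 > 0.\]
So $\xi_v - {}^{t}\xi_v$ would have rank $n \geq 3$.
\end{proof}

\begin{lemma}
\label{lem:holomorphic}
If some point $(x,\xi)$ in the support of $\nu$ has $\xi$ elliptic, then $\lambda_{\infty}$ is of holomorphic type.
\end{lemma}

\begin{proof}
Choose a real place $v$ with $\xi_v \neq 0$, and let $\beta_0(y) \coloneqq \Tr(y_v^2)$, so that $\beta_0(i\xi) > 0$. If $A$ has order $-1$ and its symbol is concentrated near $(x,\xi)$ and nonzero there, then
\[\beta_0(\lambda_i) \|A\varphi_i\|^2 = \langle A z_{\beta_0} \varphi_i, A\varphi_i \rangle\]
has a positive limit. Hence $\beta_0(\lambda_{\infty}) \geq 0$.

For $\beta$ of degree $d$, the operator $|\lambda_i|^{-2d} (\beta_0(\lambda_i)^d z_{\beta}^2 - \beta(\lambda_i)^2 z_{\beta_0}^d)$ annihilates $\varphi_i$. Therefore
\[\beta_0(\lambda_{\infty})^d \beta(i\xi)^2 = \beta(\lambda_{\infty})^2 \beta_0(i\xi)^d.\]
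Some $\beta$ of positive degree does not vanish at $\lambda_{\infty}$, so $\beta_0(\lambda_{\infty}) > 0$. Rescale $\xi$ so that $\beta_0(i\xi) = \beta_0(\lambda_{\infty})$. Then $\beta(\lambda_{\infty}) = \pm \beta(i\xi)$, with a sign depending only on $d$. For even $d$, taking $\beta = \beta_0^{d/2}$ shows that the sign is positive. For odd $d$, we have $\beta(i\xi) = 0$, as $\xi$ is conjugate to $-\xi$. So $\lambda_{\infty}$ is the tuple of eigenvalues of $i\xi$, which is of holomorphic type.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:newforms} and \ref{thm:vectors}]
By definition, the archimedean newform at a real place is fixed by $\mathrm{O}(n - 1)$ \cite[Definition 4.8]{Hum}. So the first assertion of Theorem \ref{thm:newforms} is a special case of the second. Approximating by smooth vectors with the same invariance, we may assume that the $\varphi_i$ are eigenforms.

Let $\mu$ be a weak-$*$ limit of $\mu_{\varphi_i}$. It is a probability measure by Theorem \ref{thm:tight}. By Proposition \ref{prop:microlocal}, its pushforward to $X$ is $\int \mu_{\xi} \, d\overline{\nu}(\xi)$. By Lemma \ref{lem:newform} or Lemma \ref{lem:holomorphic}, almost no $\xi$ is elliptic. So for almost every $\xi$, some algebra $F_v[\xi_v]$ contains either a nonzero nilpotent element or an idempotent other than $0$ and $1$. As $\mu_{\xi}$ is a Hecke measure by Lemma \ref{lem:systems} (i), it is $G_{\infty}^0$-invariant by Corollary \ref{cor:unipotent} or Theorem \ref{thm:diagonal}.

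Thus the $K_S$-average of $\mu$ is $\SL_n(F_{\infty})$-invariant, and so $\SL_n(\A)$-invariant by strong approximation. Letting $K_S$ shrink to the identity completes the proof.
\end{proof}

\section{Global Applications}
\label{sec:applications}

We first identify the limit measure.

\begin{corollary}
\label{cor:haar}
In the setting of Theorem \ref{thm:newforms} or \ref{thm:vectors}, suppose that no $\pi_i$ is isomorphic to its twist by a nontrivial Hecke character. Then $\mu_{\varphi_i}$ converges to the invariant probability measure on $[\GL_n]$.

If $F = \Q$ and $n \geq 3$, then with no condition on twists, the masses of newforms of level dividing $N$ converge to the invariant probability measure on $\Gamma_0(N) \backslash \SL_n(\R)$ as $|\lambda(\pi)| \to \infty$.
\end{corollary}

\begin{proof}
The $\SL_n(\A)$-orbits in $[\GL_n]$ are the fibres of the determinant map to the compact group $\A^{\times}/F^{\times} (\A^{\times})^n$. An $\SL_n(\A)$-invariant measure is therefore determined by its integrals against $\chi \circ \det$, where $\chi$ runs over the characters of this group. The integral of $\chi \circ \det$ against $\mu_{\varphi_i}$ vanishes unless $\pi_i \otimes \chi \cong \pi_i$. For the second assertion, only characters trivial on $\det K_0(N) = \widehat{\Z}^{\times}$ contribute, and the only such character is trivial.
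\end{proof}

Next, we replace the Eisenstein series in the Rankin--Selberg integral by a cusp form. The resulting trilinear periods tend to zero uniformly in the choice of test vectors.

\begin{corollary}
Suppose that $n$ is odd or that $F$ is totally complex, and let $\Psi$ be a fixed cusp form on $[\GL_n]$. As $\pi$ runs over unitary cuspidal automorphic representations unramified outside $S$ with $|\lambda(\pi)| \to \infty$,
\[\sup_{\varphi,\varphi'} \left|\int_{[\GL_n]} \varphi(g) \overline{\varphi'(g)} \Psi(g) \, dg\right| \to 0,\]
where the supremum is over all $K^S$-fixed unit vectors $\varphi,\varphi' \in \pi$.
\end{corollary}

\begin{proof}
The function $\Psi$ is bounded and continuous, and has mean zero on each $\SL_n(\A)$-orbit. So the assertion for $\varphi = \varphi'$ follows by applying Theorem \ref{thm:vectors} to vectors that nearly attain the supremum. The general case follows by polarisation.
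\end{proof}

\end{document}
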